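\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ft}[1]{\widehat{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sets avoiding one distance in high dimensions]{Sets avoiding one distance in high-dimensional Euclidean spaces and spheres}
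\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
How dense can a subset of $\RR^n$ be if no two of its points are at distance $1$? Delsarte's linear programming method gives the upper bound $1.165^{-n}$, and a refinement of it gives $1.268^{-n}$. For the chromatic number of $\RR^n$ the polynomial method gives the lower bound $1.239^n$.

We replace all three bases by $1+\sqrt2-o(1)=2.414\ldots$; no base above $3$ is possible. In particular, in all large dimensions a $1$-avoiding set has density exponentially smaller than $2^{-n}$.

On the sphere we find the exact exponential order, both of the largest measure of a set avoiding the inner product $t$ and of the corresponding chromatic number, for every $t\in(-1,1/3]$. The case $t=0$ confirms the exponent predicted by Kalai's double cap conjecture. The proof combines an isoperimetric argument for sets avoiding an interval of distances with a theorem on exact inner products in sparse subsets of $\ZZ^n$.
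\end{abstract}
\maketitle

\section{Introduction}

A set $A\subseteq\RR^n$ is called \emph{$1$-avoiding} if no two of its points are at distance $1$. Moser and Erd\H os asked how dense such a set can be, see Croft \cite{Croft} and Erd\H os \cite{Erdos}. The Hadwiger--Nelson problem asks how many such sets are needed to cover the space. We study both questions, and their spherical versions, as $n\to\infty$.

\begin{definition}
The supremum of the upper densities of measurable $1$-avoiding subsets of $\RR^n$ is denoted by $m_1(\RR^n)$. For $Y\subseteq\RR^n$, the \textbf{chromatic number} $\chi(Y)$ is the least number of $1$-avoiding sets, measurable or not, that cover $Y$.

For $-1<t<1$, a subset of the unit sphere $S^{n-1}$ \emph{avoids $t$} if it contains no $x,y$ with $\ip xy=t$. We write $m(n,t)$ for the supremum of the normalized measures of measurable sets avoiding $t$, and $\chi(n,t)$ for the least number of sets avoiding $t$ that cover $S^{n-1}$.
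\end{definition}

Bounding $m_1(\RR^n)$ is one of the standard applications of Delsarte's extremal problem for positive definite functions. The duality theory of that problem is now available on all locally compact Abelian groups, see Berdysheva, Farkas, Ga\'al, Ramabulana, R\'ev\'esz \cite{BFGRR} and, for two-sided sign conditions, Broucke, R\'ev\'esz \cite{BR}. For one forbidden distance, the corresponding linear program was solved by Oliveira and Vallentin \cite{OV}. Its value is $(\sqrt{e/2}+o(1))^{-n}$, where $\sqrt{e/2}=1.165\ldots$, so a better bound has to use more than positive definiteness. By adding constraints from finite configurations, Bachoc, Passuello and Thiery \cite{BPT} obtained $m_1(\RR^n)\le(1.268+o(1))^{-n}$. See DeCorte, Oliveira, Vallentin \cite{DOV} for further developments.

In the plane, such constraints led Ambrus, Csisz\'arik, Matolcsi, Varga and Zs\'amboki \cite{ACMVZ} to a proof of Erd\H os's conjecture $m_1(\RR^2)<1/4$. Its analogue $m_1(\RR^n)<2^{-n}$ would follow from a conjecture of Larman and Rogers \cite{LR}. To our knowledge it has not been proved for any $n\ge3$.

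For the chromatic number, the exponential lower bound $(1.207\ldots+o(1))^n$ is due to Frankl and Wilson \cite{FW}, and Raigorodskii \cite{Rai00} raised the base to $1.239\ldots$. These are the best asymptotic bounds we know of. In the other direction, Larman and Rogers \cite{LR} proved $\chi(\RR^n)\le(3+o(1))^n$, and their construction gives $m_1(\RR^n)\ge(3+o(1))^{-n}$. Our first result is the following.

\begin{theorem}\label{thm:euclid}
As $n\to\infty$ we have
\[
m_1(\RR^n)\le(1+\sqrt2-o(1))^{-n},\qquad
\chi(\RR^n)\ge\chi(\QQ^n)\ge(1+\sqrt2-o(1))^{n}.
\]
In particular, $m_1(\RR^n)<2^{-n}$ for all sufficiently large $n$.
\end{theorem}

On the sphere, the problem of determining $m(n,0)$ goes back to Witsenhausen \cite{Wit}. Kalai's \textbf{double cap conjecture} \cite{Kalai} states that two opposite open caps of radius $\pi/4$ are optimal, which would give $m(n,0)=(\sqrt2+o(1))^{-n}$. The method of Frankl and Wilson yields exponential bounds with smaller bases. For general $t$, see Raigorodskii \cite{Rai12} for lower bounds and Prosanov \cite{Pro} for upper bounds on $\chi(n,t)$. Put
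\begin{equation}\label{eq:b}
b(t):=\begin{cases}\sqrt{2/(1-t)},&-1<t\le1/3,\\[2pt] \sqrt t+\sqrt{1+t},&1/3\le t<1.\end{cases}
\end{equation}

\begin{theorem}\label{thm:sphere}
For fixed $t\in(-1,1)$ and $n\to\infty$ we have
\[
m(n,t)\le(b(t)-o(1))^{-n},\qquad \chi(n,t)\ge(b(t)-o(1))^n.
\]
For $t\le1/3$ both estimates are sharp:
\[
\lim_{n\to\infty}m(n,t)^{-1/n}=\lim_{n\to\infty}\chi(n,t)^{1/n}=\sqrt{\frac2{1-t}} .
\]
In particular, $m(n,0)=(\sqrt2+o(1))^{-n}$.
\end{theorem}

Both results follow from one statement on the lattice points of a sphere, Theorem \ref{thm:main}, which we formulate in Section \ref{sec:main}. What remains open is described in Remark \ref{rem:open}.

The proof has two independent parts. In the first we suppose that a whole interval of inner products is forbidden. We enlarge the set by certain averages of its points, and show that the enlarged set splits into clusters of small diameter. The neighborhoods of the set then grow as fast as those of a single cap, up to the radius at which Rankin's bound for spherical codes \cite{Rankin} ceases to apply. Counting overlaps in this way goes back to Blichfeldt \cite{Blich}. Our averages are finite-dimensional relatives of the types of Krivine and Maurey \cite{KM}.

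In the second part we pass from one forbidden value to a forbidden interval. This needs a theorem in the spirit of Frankl and R\"odl \cite{FR}, but for sets of density $5^{-n}$ in a large grid rather than $(1-\ve)^n$ in a fixed alphabet. We prove it by a variational argument and the circle method. The Gaussian behavior of inner products in large sets was studied by Chakrabarti and Regev \cite{CR}, and maximizing entropy plus a function of the mean is the mean-field device used, e.g., by Eldan \cite{Eldan}.

Section \ref{sec:geom} contains the geometric argument. In Section \ref{sec:back} we collect the tools from entropy and Fourier analysis, which are used in Section \ref{sec:exact} to prove the theorem on exact inner products. The two parts are combined in Section \ref{sec:main}.

\section{The geometric approach and the case of a forbidden interval}
\label{sec:geom}

Let $B^n$ be the closed unit ball of $\RR^n$, $n\ge2$, and let $\omega$ be the normalized measure on $S^{n-1}$. Distances on spheres are measured as angles, and $E_\eta$ is the closed $\eta$-neighborhood of $E\subseteq S^{n-1}$. We write $v(a)$ for the measure of a cap of radius $a$. Being proportional to $\int_0^a\sin^{n-2}u\dd u$, the function $v$ is log-concave on $(0,\pi]$, and
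\begin{equation}\label{eq:cap}
v(a)^{1/n}\to\sin a\qquad(n\to\infty,\ 0<a\le\pi/2).
\end{equation}

Fix $t\in(-1,1)$ and set
\[
\theta:=\tfrac12\arccos t,\qquad
\psi_t:=\begin{cases}\pi/2-\theta,&t\le1/3,\\ \arccos\sqrt t,&t\ge1/3.\end{cases}
\]
Since $\sin^2\theta=(1-t)/2$, every $\psi\in(0,\psi_t)$ satisfies $\theta+\psi<\pi/2$ and $\cos^2\psi>t$. Moreover,
\begin{equation}\label{eq:bpsi}
b(t)=\frac{\sin(\theta+\psi_t)}{\sin\theta}.
\end{equation}
For a finite nonempty set $F\subset B^n$ and $0<\sigma<\pi/2$ we define
\[
U_F(\sigma):=\{y\in S^{n-1}:\ip xy\ge\cos\sigma\text{ for some }x\in F\}.
\]
If $F\subset S^{n-1}$, this is the $\sigma$-neighborhood of $F$.

\begin{theorem}\label{thm:gap}
Let $0<\tau<1$ and $0<2\alpha<\psi<\psi_t$. There is a constant $C=C(\tau,\alpha)$, independent of $n$, with the following property. If a finite nonempty set $F\subset B^n$ satisfies
\begin{equation}\label{eq:gap}
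|\ip x{x'}-t|>\tau\qquad\text{for all }x,x'\in F,
\end{equation}
then
\[
\omega(U_F(\alpha))\le C\,\frac{v(\theta+2\alpha)}{v(\theta+\psi)}.
\]
\end{theorem}

We use the isoperimetric inequality of L\'evy and Schmidt, see \cite{FLM}: if $E\subseteq S^{n-1}$ is compact and $\omega(E)=v(a)>0$, then $\omega(E_\eta)\ge v(a+\eta)$ whenever $a+\eta\le\pi$.

\begin{lemma}\label{l:iso}
Let $a^*,\eta>0$ and $a^*+\eta\le\pi/2$. If a compact set $E\subset S^{n-1}$ has diameter at most $2a^*$, then
\[
\omega(E_\eta)\ge\frac{v(a^*+\eta)}{v(a^*)}\,\omega(E).
\]
\end{lemma}
\begin{proof}
We may suppose that $\omega(E)=v(a)>0$. For $0<\eta'<\pi/2-a^*$ the sets $E_{\eta'}$ and $-E_{\eta'}$ are disjoint, so $\omega(E_{\eta'})\le1/2$. By the isoperimetric inequality $a+\eta'\le\pi/2$, whence $a\le a^*$. The same inequality and log-concavity give $\omega(E_\eta)/\omega(E)\ge v(a+\eta)/v(a)\ge v(a^*+\eta)/v(a^*)$.
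\end{proof}

For the rest of the section we fix $F$ satisfying \eqref{eq:gap}.

\begin{definition}
A vector $c\in B^n$ is \emph{faithful} if for every $w\in B^n$ there is $x\in F$ with
\[
|\ip{x-c}w|\le\frac\tau4\,(1-|c|^2).
\]
The set of faithful vectors is denoted by $\cK$, and $\cK^+:=\{c\in\cK:|c|^2>t\}$. Join $c,c'\in\cK^+$ by an edge if $|c-c'|\le\tau$. The connected components of this graph are called \emph{clusters}.
\end{definition}

Clearly $F\subseteq\cK$, and $\cK$ is compact because $F$ is finite.

\begin{lemma}\label{l:cluster}
There are finitely many clusters, and they are compact. If $c,c'$ lie in the same cluster, then $\ip c{c'}>t$.
\end{lemma}
\begin{proof}
Let $c,c'\in\cK$. Choose $x\in F$ with $|\ip{x-c}{c'}|\le\tau/4$, and then $x'\in F$ with $|\ip{x'-c'}x|\le\tau/4$. By \eqref{eq:gap},
\begin{equation}\label{eq:gap2}
|\ip c{c'}-t|>\tau/2\qquad(c,c'\in\cK).
\end{equation}
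Taking $c=c'$ shows that $\cK^+$ is closed. Distinct clusters are at distance at least $\tau$, and the first assertion follows. Now fix $c\in\cK^+$. The function $\ip c\cdot$ exceeds $t$ at $c$ and changes by at most $\tau$ along an edge. By \eqref{eq:gap2} it exceeds $t$ on the whole cluster of $c$.
\end{proof}

Put $\kappa:=1-\cos\alpha$ and $\gamma:=\kappa\tau^2/8$. For $y\in S^{n-1}$ we define
\begin{align*}
\varphi(y)&:=\max_{c\in\cK}\bigl(\ip cy-\kappa|c|^2\bigr),\\
\cN(y)&:=\{c\in\cK:\ip cy-\kappa|c|^2\ge\varphi(y)-\gamma\}.
\end{align*}
The term $-\kappa|c|^2$ rewards averaging. This is what makes the next lemma true.

\begin{lemma}[Bounded overlap]\label{l:overlap}
There is $M=M(\tau)$ such that each $\cN(y)$ meets at most $M$ clusters.
\end{lemma}
\begin{proof}
Choose an integer $k\ge2$ with $\sqrt{3/k}\le\frac\tau4(\tau^2/4-1/k)$. Suppose that $\cN(y)$ meets more than $M$ clusters, and take a point of $\cN(y)$ from each. If $M$ is large in terms of $k$, the pigeonhole principle and Ramsey's theorem yield $c_1,\dots,c_k$ among these points, and $s\in[-1,1]$, such that
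\[
|c_i-c_j|>\tau,\qquad \bigl||c_i|^2-|c_j|^2\bigr|\le\frac1k,\qquad |\ip{c_i}{c_j}-s|\le\frac1k\qquad(i\ne j).
\]
Their average $c$ satisfies
\begin{equation}\label{eq:short}
|c|^2=\frac1k\sum_i|c_i|^2-\frac1{2k^2}\sum_{i,j}|c_i-c_j|^2\le\frac1k\sum_i|c_i|^2-\frac{\tau^2}4 .
\end{equation}
Hence $\ip cy-\kappa|c|^2\ge\varphi(y)-\gamma+\kappa\tau^2/4>\varphi(y)$. We reach a contradiction by showing that $c$ is faithful.

Let $w\in B^n$ and $a_i:=\ip{c_i-c}w$. Since $\sum a_i=0$, we have $\sum a_i^2=\ip{\sum a_ic_i}w$, and therefore
\begin{align*}
\Bigl(\sum_i a_i^2\Bigr)^2&\le\Bigl|\sum_i a_ic_i\Bigr|^2=\sum_{i,j}a_ia_j\bigl(\ip{c_i}{c_j}-s\bigr)\\
&\le2\sum_ia_i^2+\frac1k\Bigl(\sum_i|a_i|\Bigr)^2\le3\sum_ia_i^2 .
\end{align*}
So $|a_i|\le\sqrt{3/k}$ for some $i$. By \eqref{eq:short}, $1-|c|^2\ge1-|c_i|^2+\tau^2/4-1/k$. As $c_i$ is faithful, there is $x\in F$ with
\[
|\ip{x-c}w|\le\frac\tau4(1-|c_i|^2)+\sqrt{3/k}\le\frac\tau4(1-|c|^2).\qedhere
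\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $0<\eta\le\gamma/2$ and $\alpha\le\sigma\le\psi-\alpha-\eta$. We claim that
\begin{equation}\label{eq:step}
M\,\omega(U_F(\sigma+\eta))\ge\frac{v(\theta+\sigma+\alpha+\eta)}{v(\theta+\sigma+\alpha)}\,\omega(U_F(\sigma)).
\end{equation}
Let $y\in U_F(\sigma)$, and let $c$ attain the maximum in $\varphi(y)$. Since $F\subseteq\cK$,
\begin{equation}\label{eq:near}
\ip cy\ge\varphi(y)\ge\cos\sigma-\kappa\ge\cos(\sigma+\alpha).
\end{equation}
Thus $|c|^2\ge\cos^2\psi>t$, that is, $c\in\cK^+$. For a cluster $\cC$, let $E^{\cC}$ be the set of those $y\in U_F(\sigma)$ for which the maximum is attained in $\cC$. These sets are compact and cover $U_F(\sigma)$.

Take $y,y'\in E^{\cC}$ with maximizers $c,c'\in\cC$, and lift the latter to the unit vectors
\[
\hat c:=\bigl(c,\sqrt{1-|c|^2},0\bigr),\qquad \hat c':=\bigl(c',0,\sqrt{1-|c'|^2}\bigr)
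\]
of $\RR^{n+2}$. By \eqref{eq:near} and Lemma \ref{l:cluster}, the angles between consecutive members of $y,\hat c,\hat c',y'$ are at most $\sigma+\alpha$, $2\theta$ and $\sigma+\alpha$. So $E^{\cC}$ has diameter at most $2(\theta+\sigma+\alpha)$. Lifting the points of $F$ in the same way shows that $(E^{\cC})_\eta\subseteq U_F(\sigma+\eta)$.

Next let $z$ be within distance $\eta$ of $y\in E^{\cC}$, and let $c\in\cC$ be a maximizer for $y$. As $\varphi$ is $1$-Lipschitz,
\[
\ip cz-\kappa|c|^2\ge\varphi(y)-\eta\ge\varphi(z)-2\eta,
\]
so $\cC$ meets $\cN(z)$. By Lemma \ref{l:overlap}, no point lies in more than $M$ of the sets $(E^{\cC})_\eta$. Applying Lemma \ref{l:iso} to each $E^{\cC}$ and summing, we obtain \eqref{eq:step}.

Finally, divide $[\alpha,\psi-\alpha]$ into $r:=\lceil\pi/\gamma\rceil$ equal intervals and apply \eqref{eq:step} to each. The product telescopes, and $\omega(U_F(\psi-\alpha))\le1$ gives the assertion with $C=M^r$.
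\end{proof}

In view of \eqref{eq:cap} and \eqref{eq:bpsi}, this already proves the bound $(b(t)-o(1))^{-n}$ for sets avoiding a fixed interval around $t$. The rest of the paper reduces a single forbidden value to this case.

\section{Background material on entropy and exponential sums}
\label{sec:back}

For an even positive integer $\ell$ let
\[
Q_\ell:=\{-\ell/2,\dots,\ell/2-1\}^n.
\]
Suppose that $2L^2\mid\ell$. Then $Q_\ell$ splits into $L^n$ cubes of side $\ell/L$, which we call \emph{blocks}. An \emph{$L$-cell} is the intersection of a block with a residue class of $\ZZ^n$ modulo $L$. There are $L^{2n}$ cells, all of the same size.

\begin{definition}
A nonempty set $S\subseteq Q_\ell$ is \emph{$(L,\ve)$-spread} if every $L$-cell contains at most $e^{\ve n}L^{-2n}|S|$ of its points.
\end{definition}

An $(L,\ve)$-spread set is also $(L_0,\ve)$-spread for every divisor $L_0$ of $L$.

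\subsection{Entropy and transportation}
Let $\mu$ be a probability measure on $S\subseteq Q_\ell$, with Shannon entropy $H(\mu)$. We put $\Delta(\mu):=\log|S|-H(\mu)\ge0$. If $x$ has law $\mu$, we write $X:=x/\ell\in[-\frac12,\frac12]^n$, and denote the mean and the covariance matrix of $X$ by $m$ and $\Sigma$. The letter $G$ stands for a uniformly distributed point of $[-\frac12,\frac12]^n$.

\begin{lemma}\label{l:transport}
If $S$ is $(L,\ve)$-spread, then $X$ and $G$ can be coupled so that
\[
|m|^2\le\EE|X-G|^2\le\Delta(\mu)+(\ve+2L^{-2})n .
\]
\end{lemma}
\begin{proof}
Talagrand's inequality \cite{Tal} says that a law with relative entropy $h$ with respect to the standard Gaussian measure can be coupled with that measure at mean square distance at most $2h$. Apply the Gaussian distribution function in each coordinate. It is $(2\pi)^{-1/2}$-Lipschitz, so the same statement holds for the law of $G$, with $h/\pi$ in place of $2h$.

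A block contains at most $e^{\ve n}L^{-n}|S|$ points of $S$. Hence the index of the block of $x$ has entropy at least $n\log L-\ve n-\Delta(\mu)$. Let $\widetilde X$ be uniformly distributed in the solid cube of side $1/L$ corresponding to this block. Its relative entropy with respect to $G$ is at most $\Delta(\mu)+\ve n$, and $|X-\widetilde X|^2\le n/L^2$. Couple $\widetilde X$ with $G$ and use $|X-G|^2\le2|X-\widetilde X|^2+2|\widetilde X-G|^2$. The first inequality follows from $m=\EE(X-G)$.
\end{proof}

\begin{lemma}\label{l:tilt}
For every nonempty $S\subseteq Q_\ell$ and $\ve>0$ there is a probability measure $\mu$ on $S$ with $\|\Sigma\|\le1/\ve$ and $\mu(x)\le e^{\ve n/2}/|S|$ for all $x$.
\end{lemma}
\begin{proof}
Let $w\in\RR^n$ maximize $\log\sum_{x\in S}e^{\ip w{x/\ell}}-|w|^2/(2\ve)$, and take $\mu(x)$ proportional to $e^{\ip w{x/\ell}}$. The first and second order conditions for a maximum read $w=\ve m$ and $\Sigma\le I/\ve$. In particular $|\ip w{x/\ell}|\le\ve n/4$ on $Q_\ell$.
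\end{proof}

\subsection{Bilinear exponential sums}
We write $\ee(u):=e^{2\pi iu}$, and $\|u\|$ for the distance of $u\in\RR$ from $\ZZ$. With $\ft f(\xi)=\int f(y)\ee(\ip\xi y)\dd y$, Beckner's inequality \cite{Beck} states that
\[
\|\ft f\|_k\le\bigl(p^{1/p}k^{-1/k}\bigr)^{n/2}\|f\|_p\qquad(2\le k<\infty,\ 1/p+1/k=1).
\]
For a probability density $f$ we have $\|f\|_p^k\le\|f\|_\infty$. Since $p^{k-1}\le e$, it follows that
\begin{equation}\label{eq:beckner}
\int_{\RR^n}|\ft f|^k\le(e/k)^{n/2}\|f\|_\infty .
\end{equation}
This way of using Beckner's inequality is familiar from estimates for densities of sums, see Bobkov, Chistyakov \cite{BC}.

\begin{lemma}\label{l:sums}
There are absolute constants $K,K'\ge1$ such that the following holds for all large even $\ell$. Let $\nu,\nu'$ be probability measures on $Q_\ell$ with $\nu(x),\nu'(x)\le(6/\ell)^n$ for all $x$, and put
\[
\Phi(\beta):=\sum_{x,x'}\nu(x)\nu'(x')\,\ee(\beta\ip x{x'}).
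\]
\begin{enumerate}[(i)]
\item If there is no fraction $a/q$ with $1\le q\le K$ and $|\beta-a/q|\le K\ell^{-2}$, then $|\Phi(\beta)|\le2^{-n}$.
\item Let $2L^2\mid\ell$, and let $\nu,\nu'$ give mass at most $e^{\ve n}L^{-2n}$ to each $L$-cell. If $|\beta-a/q|\le K\ell^{-2}$, where $(a,q)=1$, $q\ge2$ and $q\mid L$, then
\[
|\Phi(\beta)|\le\exp\bigl(2\ve n+2\pi Kn/L^2\bigr)\,2^{-n/2}.
\]
\item If $|\vartheta|\le K$, then $|\Phi(\vartheta/\ell^2)|\le\exp(-n\vartheta^2/K')+2\pi Kn/\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\Gamma$ be the $\ell\times\ell$ matrix $(\ee(\beta jk))_{-\ell/2\le j,k<\ell/2}$. Then $|\Phi(\beta)|\le\|\nu\|_2\|\nu'\|_2\|\Gamma\|^n\le(6\|\Gamma\|/\ell)^n$. So we may suppose $\|\Gamma\|>\ell/12$, and we have to find the fraction. We have
\[
(\ell/12)^4\le\tr(\Gamma\Gamma^*)^2\le2\ell\sum_{0\le h<\ell}\min\Bigl(\ell,\frac1{2\|\beta h\|}\Bigr)^2 .
\]
Hence, with $\delta:=1/(4\cdot12^4)$, at least $\delta\ell$ integers $h\in[0,\ell)$ satisfy $\|\beta h\|\le144/\ell$. Two of them differ by a positive integer $q\le2/\delta$, so $q\beta=a+u$ with $a\in\ZZ$ and $|u|\le288/\ell$. For each of these $h$ we have $|uh|\le288$ and $\|uh\|\le144q/\ell$. Thus $uh$ lies within $O(1/\ell)$ of one of $O(1)$ integers. If $u\ne0$, counting the $h$ gives $\delta\ell=O(1+1/(\ell|u|))$. In any case $u=O(\ell^{-2})$. This determines $K$.

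(ii) Write $\beta=a/q+\beta'$. Fix two blocks, with lowest corners $z,z'$, and write their points as $x=z+u$, $x'=z'+u'$ with $u,u'\in[0,\ell/L)^n$. Up to unimodular factors depending on $x$ alone or on $x'$ alone, $\ee(\beta'\ip x{x'})$ equals $\prod_i\ee(\beta'u_iu_i')$. Expanding the exponentials into power series, we get
\[
\ee(\beta'\ip x{x'})=\sum_j\lambda_jf_j(x)f_j'(x'),\qquad |f_j|,|f_j'|\le1,\qquad \sum_j|\lambda_j|\le e^{2\pi Kn/L^2}.
\]
In a block, each residue class modulo $q$ has mass at most $e^{\ve n}L^{-n}q^{-n}$. The matrix $(\ee(a\ip r{r'}/q))$, where $r,r'\in(\ZZ/q\ZZ)^n$, has norm $q^{n/2}$. So, summing over the two blocks,
\[
\Bigl|\sum_{x,x'}\nu(x)f_j(x)\,\nu'(x')f_j'(x')\,\ee(a\ip x{x'}/q)\Bigr|\le e^{2\ve n}L^{-2n}q^{-n/2}.
\]
It remains to sum over $j$ and over the $L^{2n}$ pairs of blocks.

(iii) We may suppose $\vartheta\ne0$. Let $x,x'$ be independent with laws $\nu,\nu'$. Add to each an independent uniform point of $[0,1)^n$, and divide by $\ell$. The resulting vectors $Y,Y'$ have densities $f,f'\le6^n$, and $|\ip Y{Y'}-\ip x{x'}/\ell^2|\le n/\ell$. Hence $\Phi(\vartheta/\ell^2)$ differs from $\EE\ft{f'}(\vartheta Y)$ by at most $2\pi Kn/\ell$. By H\"older's inequality and \eqref{eq:beckner}, for $k\ge2$,
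\[
\bigl|\EE\ft{f'}(\vartheta Y)\bigr|^k\le6^n|\vartheta|^{-n}\int|\ft{f'}|^k\le\Bigl(\frac{36^2e}{k\vartheta^2}\Bigr)^{n/2}.
\]
With $K':=36^2e^3K^2$ and $k:=K'/\vartheta^2$, the right-hand side is at most $e^{-n}$.
\end{proof}

\section{An exact inner product theorem}
\label{sec:exact}

\begin{theorem}\label{thm:exact}
There are $\delta_0>0$ and positive integers $L_0,n_0$ with the following property. Let $n\ge n_0$, $n^2\le\ell\le n^3$ and $2L_0^2\mid\ell$. Let $S,S'\subseteq Q_\ell$ be $(L_0,\delta_0)$-spread sets with $|S|,|S'|\ge5^{-n}\ell^n$. Then for every integer $d$ with $|d|\le\delta_0\ell^2n$ there are $x\in S$ and $x'\in S'$ with $\ip x{x'}=d$.
\end{theorem}

For independent uniform points of $S$ and $S'$, the value $d$ may be far out in the tail of $\ip x{x'}$. We therefore look for other measures on $S$ and $S'$, under which $\ip x{x'}$ is approximately Gaussian and $d$ is a typical value.

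Suppose that the theorem is false. Then for each $k\ge1$ there is a counterexample with $\delta_0=1/k$, $L_0=k!$ and $n\ge k$. In the rest of this section we work along this sequence, or along subsequences, and $o(\cdot)$ refers to $k\to\infty$. Thus $n\to\infty$, $d=o(\ell^2n)$, and $S,S'$ are $(L,o(1))$-spread with $L=k!$.

\begin{lemma}\label{l:clt}
Along a subsequence, there are probability measures $\mu$ on $S$ and $\mu'$ on $S'$ with $\Delta(\mu),\Delta(\mu')=o(n)$ such that, under $\mu\times\mu'$, the variable
\[
\frac{\ip x{x'}-d}{\ell^2\sqrt n}
\]
converges in distribution to a normal law of variance $1/144$.
\end{lemma}
\begin{proof}
Primes will refer to $\mu'$, and primed variables are independent of unprimed ones. Put $R:=|\ip X{X'}-d/\ell^2|$. Among all pairs of probability measures on $S$ and $S'$, choose $(\mu,\mu')$ maximizing the continuous function
\[
\Psi(\mu,\mu'):=H(\mu)+H(\mu')+\tfrac12|m|^2+\tfrac12|m'|^2-100\,\EE R .
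\]

\emph{The entropy is nearly maximal.} For the uniform measures on $S$ and $S'$, Lemma \ref{l:transport} gives couplings with $\EE|X-G|^2,\EE|X'-G'|^2=o(n)$. As $\EE|\ip G{G'}|=O(\sqrt n)$, these measures have $\EE R=o(n)$. Comparing the maximizer with them, and using Lemma \ref{l:transport} again, we obtain
\[
\Delta(\mu)+\Delta(\mu')\le\tfrac12\bigl(|m|^2+|m'|^2\bigr)+o(n)\le\tfrac12\bigl(\Delta(\mu)+\Delta(\mu')\bigr)+o(n).
\]
So $\Delta(\mu),\Delta(\mu')=o(n)$. Write $\xi:=X-m$ and $\xi':=X'-m'$. By Lemma \ref{l:transport} there are independent couplings $(X,G)$ and $(X',G')$ for which
\begin{equation}\label{eq:small}
|m|^2,\ |m'|^2,\ \EE|\xi-G|^2,\ \EE|\xi'-G'|^2=o(n).
\end{equation}

\emph{The second variation.} Let $f=f(X)$ and $g=g(X')$ be real functions of mean zero. For small real $u$, the measures $(1+uf)\mu$ and $(1+ug)\mu'$ are admissible. The second derivative of $\Psi$ at $u=0$ is non-positive, that is,
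\begin{equation}\label{eq:second}
|\EE fX|^2+|\EE gX'|^2-200\,\EE(fgR)\le\EE f^2+\EE g^2 .
\end{equation}
Taking $g=0$ and $f=\ip\xi w$ yields $|\Sigma w|^2\le\ip{\Sigma w}w$ for all $w$. Thus $\|\Sigma\|\le1$, and likewise $\|\Sigma'\|\le1$. Next take $f=\xi_i$ and $g=\pm\xi_i'$, with the same sign for all $i$, and sum over $i$. Each coordinate has variance at most $1/4$, so
\begin{equation}\label{eq:corr}
\bigl|\EE\bigl(\ip\xi{\xi'}R\bigr)\bigr|\le n/400 .
\end{equation}

\emph{The Gaussian approximation.} Define
\[
Z:=\frac{\ip G{G'}}{\sqrt n},\qquad Z_1:=\frac{\ip\xi{\xi'}}{\sqrt n},\qquad Z_2:=\frac{\ip X{X'}-\ip m{m'}}{\sqrt n}.
\]
The variable $Z$ is a normalized sum of bounded, independent, identically distributed variables. It has mean $0$, variance $1/144$ and bounded fourth moment, and it is asymptotically normal. We have
\begin{align*}
\sqrt n\,(Z_1-Z)&=\ip{\xi-G}{\xi'}+\ip G{\xi'-G'},\\
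\sqrt n\,(Z_2-Z_1)&=\ip\xi{m'}+\ip m{\xi'}.
\end{align*}
In each of the four inner products, one factor is centered, has covariance at most $I$, and is independent of the other factor. The other factor has mean square $o(n)$ by \eqref{eq:small}. Hence $Z_1-Z\to0$ and $Z_2-Z\to0$ in $L^2$.

\emph{The mean is close to $d$.} Put $s:=(\ip m{m'}-d/\ell^2)/\sqrt n$, so that
\[
\frac{\ip x{x'}-d}{\ell^2\sqrt n}=s+Z_2,\qquad R=\sqrt n\,|s+Z_2|.
\]
Since $\EE Z_1=0$, and $u\mapsto|s+u|-|s|$ is $1$-Lipschitz and vanishes at $0$,
\[
\frac1n\,\EE\bigl(\ip\xi{\xi'}R\bigr)=\EE\bigl(Z_1(|s+Z_2|-|s|)\bigr)=\EE\bigl(Z(|s+Z|-|s|)\bigr)+o(1).
\]
For $|Z|\le|s|$ the last integrand equals $\operatorname{sgn}(s)Z^2$, and its modulus never exceeds $Z^2$. If $|s|\to\infty$ along a subsequence, the modulus of the right-hand side therefore tends to $1/144$, contrary to \eqref{eq:corr}. So $s$ is bounded. Passing to a subsequence along which $s$ converges, we obtain the assertion.
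\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
We continue with the sequence of counterexamples and the measures of Lemma \ref{l:clt}. Choose $\ve=\ve_k\to0$ such that $\Delta(\mu)+\Delta(\mu')+1=o(\ve n)$. The negative part of $\log(|S|\mu(x))$ has $\mu$-mean at most $1/e$, so its positive part has mean at most $\Delta(\mu)+1$. By Markov's inequality, the set $\{x:\mu(x)\le e^{\ve n}/|S|\}$ has $\mu$-measure $1-o(1)$. Let $\nu$ be $\mu$ conditioned on this set, and define $\nu'$ similarly.

The limit law of Lemma \ref{l:clt} remains valid under $\nu\times\nu'$. Moreover, eventually $\nu,\nu'\le(6/\ell)^n$, and both measures give mass at most $e^{o(n)}L^{-2n}$ to each $L$-cell. Every positive integer $q\le K$ eventually divides $L$. By parts (i) and (ii) of Lemma \ref{l:sums}, we have $|\Phi(\beta)|\le2^{-n/3}$ for $K\ell^{-2}<|\beta|\le1/2$. As $\ell\le n^3$, Fourier inversion on $\ZZ$ gives
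\[
\ell^2\sqrt n\;\PP(\ip x{x'}=d)=\int_{|u|\le K\sqrt n}\EE\,\ee\Bigl(u\,\frac{\ip x{x'}-d}{\ell^2\sqrt n}\Bigr)\dd u+o(1),
\]
with probability and expectation taken under $\nu\times\nu'$.

By part (iii) and $\ell\ge n^2$, the integrand is bounded in modulus by $e^{-u^2/K'}+2\pi K/n$. The second term has integral $O(n^{-1/2})$ over our range, so the tails of the integral are uniformly small. The integrand converges pointwise to the Fourier transform of the limiting normal law. Consequently the integral converges to the density of this law at $0$, which is positive. So eventually $\ip x{x'}=d$ for some $x\in S$ and $x'\in S'$, a contradiction.
\end{proof}

\section{Lattice points on spheres and the main results}
\label{sec:main}

Recall the function $b(t)$ from \eqref{eq:b}.

\begin{theorem}\label{thm:main}
Let $-1<t<1$ and $1<b<b(t)$. For every sufficiently large $n$ there are positive integers $D$ and $R^2$ with $1-D^2/(2R^2)\le t$ such that the set
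\[
W:=\{p\in\ZZ^n:|p|=R\}
\]
is nonempty, and every $A\subseteq W$ with $|A|\ge b^{-n}|W|$ contains two points at distance $D$.
\end{theorem}
\begin{proof}
\emph{Step 1. The parameters.} By \eqref{eq:bpsi} we can choose $0<2\alpha<\psi<\psi_t$ such that, with $\zeta:=(1-\cos\alpha)/2<1/4$,
\begin{equation}\label{eq:choice}
(1+\zeta)\,\frac{\sin(\theta+2\alpha)}{\sin(\theta+\psi)}<\frac1b .
\end{equation}
Take $\delta_0,L_0$ from Theorem \ref{thm:exact}. Put $\ve:=\min(\delta_0/4,1/10)$, fix a multiple $L$ of $L_0$ with $L^2\ge4/\ve$, and fix an integer $J\ge2/\ve$. Finally set
\[
\tau:=\frac{\ve\zeta^2}{18L^{2J}} .
\]
None of these depends on $n$, which from now on is large.

Let $N:=2L^{2J}n^2$. Let $D$ be the least multiple of $2L^J$ for which $R_0:=D/\sqrt{2(1-t)}$ is at least $2N\sqrt n/\zeta$. Write $B(r)$ for the ball of radius $r$ about the origin. Since $R_0/n^{3/2}\to\infty$, comparison with unit cubes shows that at least $(1-e^{-1/2}-o(1))\vol B(R_0)$ lattice points satisfy $(1-1/n)R_0^2<|p|^2\le R_0^2$. Let $R^2$ be the most frequent value of $|p|^2$ among them. Then
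\begin{equation}\label{eq:W}
|W|\ge\frac{\vol B(R)}{R^2},\qquad \frac{N\sqrt n}\zeta\le R\le\frac{3N\sqrt n}\zeta .
\end{equation}
Two points of $W$ are at distance $D$ if and only if their inner product is the integer $T:=R^2-D^2/2$. By the choice of $R$ we have $t-O(1/n)\le T/R^2\le t$.

Suppose that $A\subseteq W$ has $|A|\ge b^{-n}|W|$ and contains no two points at distance $D$.

\emph{Step 2. The choice of a scale.} For $0\le j\le J$, partition $\RR^n$ into half-open cubes of side $N/L^j$ with vertices in $(N/L^j)\ZZ^n$. A \emph{cell of level $j$} is the intersection of such a cube with a residue class of $\ZZ^n$ modulo $L^j$. All these cubes have diameter at most $\zeta R$. For $p\in A$ let $\rho_j(p)$ be the proportion of the cell of level $j$ containing $p$ that belongs to $A$.

The cubes of side $N$ meeting $W$ lie in $B((1+\zeta)R)$. So at most $4^{-n}(1+\zeta)^n\vol B(R)$ points of $A$ have $\rho_0(p)<4^{-n}$. By \eqref{eq:W} and $b<3$, this is at most $|A|/2$. For each of the other points there is a least $j<J$ with $\rho_{j+1}(p)\le e^{\ve n}\rho_j(p)$, as otherwise $\rho_J(p)>e^{2n}4^{-n}>1$. For this $j$ we have $\rho_j(p)\ge4^{-n}$.

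Fix $j$ and a set $A_1\subseteq A$ with $|A_1|\ge|A|/(4J)$ such that all $p\in A_1$ have this $j$ and the same parity of $\sum_i\lfloor p_i/L^j\rfloor$. Put
\[
g:=L^j,\qquad \ell:=N/L^{2j}.
\]
Then $n^2\le\ell\le n^3$ and $2L^2\mid\ell$. Each cell $P$ of level $j$ has the form $z_P+gQ_\ell$ with $z_P\in P$, and the cells of level $j+1$ in $P$ correspond to the $L$-cells of $Q_\ell$.

Call $P$ \emph{rich} if $|A_1\cap P|\ge|A\cap P|/(8J)>0$. The rich cells contain at least $|A|/(8J)$ points of $A_1$, so there are at least $|A|/(8J\ell^n)$ of them. Let $\cP$ be the family of rich cells in the residue class modulo $g$ that contains the most. These cells lie in distinct cubes of side $g\ell$, and the union $\Omega$ of those cubes satisfies
\begin{equation}\label{eq:Omega}
\vol\Omega\ge|A|/(8J).
\end{equation}
For $P\in\cP$ define $S_P\subseteq Q_\ell$ by $A_1\cap P=z_P+gS_P$. Then $|S_P|\ge4^{-n}\ell^n/(8J)$. Each $L$-cell meeting $S_P$ contains at most $e^{\ve n}L^{-2n}|A\cap P|\le8Je^{\ve n}L^{-2n}|S_P|$ of its points. Hence $S_P$ is $(L,2\ve)$-spread.

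\emph{Step 3. The centers.} Let $\mu_P$ be the measure on $S_P$ given by Lemma \ref{l:tilt}, and let $m_P$ be the mean of $x/\ell$ under it. As $\Delta(\mu_P)\le\ve n/2$, Lemma \ref{l:transport} gives $|m_P|^2\le3\ve n$. Put
\[
c_P:=(z_P+g\ell m_P)/R,\qquad F:=\{c_P:P\in\cP\}.
\]
The point $Rc_P$ is an average of points of $A\cap P$. So $c_P\in B^n$, and $Rc_P$ lies in the cube of $P$.

We claim that $F$ satisfies \eqref{eq:gap}. Suppose instead that $|\ip{c_P}{c_{P'}}-t|\le\tau$ for some $P,P'\in\cP$, and abbreviate $z=z_P$, $z'=z_{P'}$. We have $|z|,|z'|\le2R$. By Chebyshev's inequality, with $\mu_P$-probability at least $1/2$,
\[
|\ip{x/\ell-m_P}{z'}|\le2R\sqrt{2/\ve}.
\]
The integer $\ip x{z'}$ takes only $n^{O(1)}$ values, and $\mu_P(x)\le e^{\ve n/2}/|S_P|$. So there is $S\subseteq S_P$ with $|S|\ge e^{-\ve n}|S_P|$ on which this inequality holds and $\ip x{z'}$ is constant. Choose $S'\subseteq S_{P'}$ in the same way, with $z$ in place of $z'$. Both sets are $(L,3\ve)$-spread, hence $(L_0,\delta_0)$-spread, and they have at least $5^{-n}\ell^n$ elements.

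For $x\in S$ and $x'\in S'$, the points $p=z+gx$ and $p'=z'+gx'$ of $A_1$ satisfy
\[
\ip p{p'}=\Lambda+g^2\ip x{x'},\qquad \Lambda:=\ip z{z'}+g\ip x{z'}+g\ip z{x'},
\]
where $\Lambda$ does not depend on $x,x'$. By \eqref{eq:W}, $R^2\le9L^{2J}\zeta^{-2}g^2\ell^2n$. Therefore
\begin{align*}
|R^2\ip{c_P}{c_{P'}}-\Lambda|&\le g^2\ell^2|\ip{m_P}{m_{P'}}|+4g\ell R\sqrt{2/\ve}\le(3\ve+o(1))g^2\ell^2n,\\
|T-R^2\ip{c_P}{c_{P'}}|&\le(\tau+O(1/n))R^2\le(\ve/2+o(1))g^2\ell^2n .
\end{align*}
Thus $d:=(T-\Lambda)/g^2$ satisfies $|d|\le\delta_0\ell^2n$.

Moreover, $d$ is an integer. Indeed, $(p-p')/g$ is an integer vector with even coordinate sum, by the choice of $\cP$ and $A_1$. So $2g^2$ divides $|p-p'|^2$, and it also divides $D^2$. Hence $g^2$ divides $(|p-p'|^2-D^2)/2=T-\ip p{p'}$.

Theorem \ref{thm:exact} now provides $x\in S$ and $x'\in S'$ with $\ip x{x'}=d$. Then $\ip p{p'}=T$, contrary to the assumption on $A$. The claim is proved.

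\emph{Step 4. The conclusion.} If $y\in\Omega$ lies in the cube of $P\in\cP$, then $|y/R-c_P|\le\zeta$ and $1-\zeta\le|y|/R\le1+\zeta$. So $\ip{c_P}{y/|y|}\ge1-2\zeta=\cos\alpha$. Thus $\Omega$ is contained in the part of $B((1+\zeta)R)$ lying in the cone over $U_F(\alpha)$. By \eqref{eq:Omega}, \eqref{eq:W} and Theorem \ref{thm:gap},
\[
\frac{|A|}{|W|}\le8JR^2(1+\zeta)^n\omega(U_F(\alpha))\le8JCR^2(1+\zeta)^n\frac{v(\theta+2\alpha)}{v(\theta+\psi)} .
\]
Here $R=O(n^{5/2})$. By \eqref{eq:cap} and \eqref{eq:choice}, the right-hand side is less than $b^{-n}$ for large $n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
Let $1<b<1+\sqrt2$, and choose $t<1$ with $b(t)>b$. For large $n$, Theorem \ref{thm:main} gives a finite set $V:=W/D\subset\QQ^n$ whose $1$-avoiding subsets have fewer than $b^{-n}|V|$ elements. Hence $\chi(\QQ^n)\ge b^n$.

If $A\subseteq\RR^n$ is measurable and $1$-avoiding, then $\sum_{w\in V}\mathbf 1_A(y+w)\le b^{-n}|V|$ for every $y$. Averaging over $y$ in large balls shows that $A$ has upper density at most $b^{-n}$.
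\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $1<b<b(t)$, and take $W,D,R$ from Theorem \ref{thm:main} in dimension $n-1$. Since $t':=1-D^2/(2R^2)\le t$, there is $s\in[0,1)$ with $(1-s)t'+s=t$. The map $p\mapsto(\sqrt{1-s}\,p/R,\sqrt s)$ sends $W$ onto a set $V\subset S^{n-1}$, and it sends pairs at distance $D$ to pairs with inner product $t$. So every subset of $V$ avoiding $t$ has fewer than $b^{-(n-1)}|V|$ elements. This gives $\chi(n,t)\ge b^{n-1}$. Averaging over all rotations of $V$ gives $m(n,t)\le b^{-(n-1)}$.

Conversely, a cap of radius $a<\theta$ avoids $t$. It has measure $(\sin a+o(1))^n$, and by Rogers \cite{Rogers} the sphere can be covered by $(\sin a+o(1))^{-n}$ such caps. Let $a\to\theta$, and note that $b(t)=1/\sin\theta$ for $t\le1/3$.
\end{proof}

\begin{remark}[Borsuk's problem]
The map $x\mapsto x\otimes x$ used by Kahn and Kalai \cite{KK} sends $S^{n-1}$ into a Euclidean space of dimension $d=n(n+1)/2$, and it sends orthogonal pairs to diametral pairs. So the case $t=0$ of Theorem \ref{thm:sphere} gives sets in $\RR^d$ that cannot be split into fewer than $(2^{1/\sqrt2}-o(1))^{\sqrt d}$ parts of smaller diameter. Here $2^{1/\sqrt2}=1.632\ldots$.
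\end{remark}

\begin{remark}[What remains open]\label{rem:open}
Our results concern exponential orders. They do not give the exact form of the double cap conjecture, and we have not computed the dimension from which $m_1(\RR^n)<2^{-n}$ holds. Nor do they give the original conjecture of Larman and Rogers, that a closed $1$-avoiding subset of the unit ball occupies less than $2^{-n}$ of its volume. The relevant base there is $b(1/2)=1.93\ldots$.

The true base in Theorem \ref{thm:euclid} is left between $1+\sqrt2$ and $3$. This gap is tied to a packing problem. Suppose that a periodic packing of unit balls becomes a covering when the radii are multiplied by $\lambda$. Shrink its Voronoi cells about their centers by a factor slightly below $1/(1+\lambda)$. The diameters of the pieces are then smaller than the distances between them, whence $m_1(\RR^n)\ge(1+\lambda)^{-n}$. Maximal packings have $\lambda\le2$. So proving the base $3$ for $m_1(\RR^n)$ would show that no periodic packing has $\lambda$ bounded below $2$ in high dimensions.
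\end{remark}

\end{document}
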